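# Well-posedness of the 3D Euler and Navier–Stokes equations by Kraichnan and Lie transport noise, uniformly in the viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the incompressible Euler and Navier–Stokes equations on $\mathbb T^3$, with either Lie transport (SALT) noise or energy-preserving transport noise. The noise has the Kraichnan spectrum with a small Hölder exponent. For every initial velocity in $L^p$, $p>3$, and every noise intensity $\kappa>0$, we prove local existence and pathwise uniqueness, including at zero viscosity. In particular, bounded weak solutions of the stochastic 3D Euler equations are unique. The solution is global with probability at least $1-C(\|u_0\|_{L^p}/\kappa)^p$, uniformly in the viscosity, and the inviscid limit holds with a rate. Truncating the spectrum shows that finitely many smooth SALT fields prevent blow-up for the 3D Navier–Stokes equations, without hyperviscosity, with probability arbitrarily close to one.

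## 1. Introduction

### 1.1 The equations

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ carry normalized measure. Write $e_k=e^{ik\cdot x}$, and $\|\cdot\|_p$ for the $L^p$ norm. As in [GC], $\Pi$ is the orthogonal projection onto mean-zero divergence-free fields. Its symbol is $\Pi_k=I-k\otimes k/|k|^2$, with $\Pi_0=0$. All velocities and forces below are real, mean-zero and divergence-free.

Fix $\kappa>0$ and $\alpha\in(0,\frac12]$, and put
$$\theta_l^2=\kappa\,\alpha\,|l|^{-3-2\alpha}\quad(l\in\mathbb Z^3\setminus\{0\}),\qquad \gamma=2-2\alpha .$$
For each pair $\pm l$ choose a representative $l$ and an orthonormal basis of $l^\perp$. For each vector $z$ of this basis take the two fields
$$\sqrt2\,\theta_l\,z\cos(l\cdot x),\qquad \sqrt2\,\theta_l\,z\sin(l\cdot x).$$
Enumerate all these fields as $\sigma_n$, with wave vectors $l_n$, and write $\theta_n=\theta_{l_n}$. The fields $\sigma_n/\theta_n$ are orthonormal in $L^2$.

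Let $W^n$ be independent Brownian motions on a filtered probability space satisfying the usual conditions. Then $\sum_n\sigma_nW^n$ is the incompressible Kraichnan field. It is $C^{\alpha'}$ in space for every $\alpha'<\alpha$, and its variance per unit time is comparable to $\kappa$.

For $a\in\{0,1\}$ set
$$B_nu=\Pi\Big(\sigma_n\cdot\nabla u+a\sum_{i=1}^3u^i\nabla\sigma_n^i\Big).$$
For a viscosity $\nu\ge0$ and a cutoff $N\in[1,\infty]$ we study
$$du+\Pi\operatorname{div}(u\otimes u)\,dt+\sum_{|l_n|\le N}B_nu\circ dW^n=\nu\Delta u\,dt .\tag{1.1}$$
The case $a=1$ is Holm's SALT model [Ho], which includes stochastic vortex stretching. The case $a=0$ is energy-preserving transport noise. As usual, (1.1) means the Itô equation
$$du=\big[(\nu\Delta+S_N)u-\Pi\operatorname{div}(u\otimes u)\big]dt-\sum_{|l_n|\le N}B_nu\,dW^n,\qquad S_N=\frac12\sum_{|l_n|\le N}B_n^2 .\tag{1.2}$$

We call $(\nu,N)$ **admissible** if $\nu\ge\kappa N^{-2\alpha}$. There are two cases:

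* $N=\infty$ and any $\nu\ge0$, which includes the Euler equations;
* $\nu>0$, with a smooth noise consisting of sufficiently many modes.

### 1.2 Previous results

**Navier–Stokes.** Goodair and Crisan [GC] constructed unique maximal strong solutions of the SALT Navier–Stokes equations. The natural next question is whether the noise can make them global.

Flandoli and Luo [FL] proved global existence with high probability when the noise transports the vorticity but its stretching term is omitted. For $a=0$, Agresti proved such a result first with hyperviscosity [A1]. He then proved it with the ordinary Laplacian [A2], for fixed viscosity and data in balls of subcritical spaces such as $H^{1/2+\varepsilon}$. The proof in [A2] uses the energy balance, which fails for $a=1$. For $a=1$ the best result is that of Agresti, Butori and Luongo [ABL], which requires a dissipation symbol growing faster than $|k|^2$.

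**Euler.** Bounded weak solutions of the deterministic equations are not unique [DS], even for vortex-sheet data and under the energy inequality [Sz]. With smooth transport noise, smooth solutions exist locally [CFH], but non-uniqueness persists for Hölder solutions [HLP]. Blow-up of smooth 3D solutions can be delayed by noises of other types [GV, JR].

Rough Kraichnan noise is known to restore uniqueness in two dimensions, where the vorticity is a transported scalar [CM, BG, GLP, LT]. Regularization estimates for second moments are known for the linear scalar and vector models [GGM, BGM]. I know of no earlier well-posedness theorem for the 3D Euler equations with Kraichnan noise.

### 1.3 New results

Let $X^r$ be the space of mean-zero divergence-free fields in the Besov space $B^r_{p,p}$; its norm is given in Section 2. For $p\ge2$ we have $\|u\|_{X^0}\lesssim\|u\|_p$. Fix finite exponents with
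$$3<p\le q<\tfrac32p,\qquad 0\le s<1+\frac1p-\frac6q .\tag{1.3}$$
For every $p>3$ one can take $s=0$ and a suitable $q$. For $p>5$ one can take $q=p$ and any $0\le s<1-5/p$.

A **local solution** is a pair $(u,\tau)$, where $\tau\le\infty$ is a stopping time and $u$ is progressively measurable, such that almost surely:

* $u\in L^{2p}(0,\tau\wedge T;L^q)$ for all $T<\infty$;
* each Fourier coefficient of $u$ is continuous and satisfies the corresponding component of (1.2) for finite $t\le\tau$.

No spatial regularity and no energy inequality are required. Formula (2.6) and Lemma 6 below show that all terms make sense.

**Theorem 1.** *There are $\alpha_0,c,C>0$, depending only on $(p,q,s)$, with the following property. Let $a\in\{0,1\}$, $0<\alpha\le\alpha_0$ and $\kappa>0$. Let $(\nu,N)$ be admissible and $u_0\in X^s$.*

1. *(Uniqueness.) Any two local solutions $(u,\tau)$ and $(u',\tau')$ with datum $u_0$ agree almost surely up to time $\tau\wedge\tau'$.*

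2. *(Existence.) There is a local solution $(u,\tau)=(u^{\nu,N},\tau^{\nu,N})$ with $\tau>0$ almost surely and with continuous paths in $X^s$. It satisfies*
$$\mathbb E\sup_{t\le\tau}e^{c\kappa t}\|u(t)\|_{X^s}^p+\kappa\,\mathbb E\int_0^\tau e^{c\kappa t}\|u\|_{X^{s+\gamma/p}}^p\,dt\le C\|u_0\|_{X^s}^p .$$
*The solutions for two data satisfy $\mathbb E\sup_{t\le\tau\wedge\tau'}\|u-u'\|_{X^s}^p\le C\|u_0-u_0'\|_{X^s}^p$.*

3. *(Global existence.) $\ \mathbb P(\tau=\infty)\ge1-C(\|u_0\|_{X^0}/\kappa)^p$.*

4. *(Smoothness.) If $N<\infty$ and $u_0\in L^2$, then $u$ is continuous with values in $C^\infty$ for $0<t\le\tau$. If moreover $u_0\in H^1$, then $u\in C([0,\tau\wedge T];H^1)\cap L^2(0,\tau\wedge T;H^2)$ for all $T<\infty$.*

Taking $(\nu,N)=(0,\infty)$ and $p=q=6$ gives the following statement, with an absolute $\alpha_0$ and for arbitrarily small $\kappa$. *The stochastic 3D Euler equations are locally well posed for every bounded datum, including vortex sheets, and bounded weak solutions are pathwise unique.* Taking $p=q$ large and $s>3/p$ gives Hölder continuous solutions for Hölder data. The solutions are probabilistically strong, since the theorem applies to the Brownian filtration.

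**Corollary 2 (SALT noise prevents blow-up).** *Let $\nu>0$, $p>3$, $M>0$ and $\varepsilon>0$. There are finitely many divergence-free trigonometric polynomials $\sigma_n$ with the following property. Whenever $\|u_0\|_p\le M$, the SALT Navier–Stokes equations have a unique solution that is smooth for $t>0$ and global with probability at least $1-\varepsilon$. If also $u_0\in H^1$, the maximal solution $(u,\Theta)$ of [GC, Theorem 2.5] satisfies $\mathbb P(\Theta=\infty)\ge1-\varepsilon$.*

This removes the hyperviscosity of [ABL]. For $a=0$, Theorem 1 also gives the global regularity conclusion of [A2], with a different noise spectrum.

**Theorem 3 (inviscid limit).** *In the setting of Theorem 1 there is a stopping time $\tau_*>0$ such that*
$$\mathbb P(\tau_*=\infty)\ge1-C(\|u_0\|_{X^0}/\kappa)^p,\qquad \tau^{\nu,\infty}\ge\tau_*\ \text{ a.s. for every }\nu\in[0,\kappa].$$
*For admissible $(\nu,N)$ put $\delta=\nu/\kappa+N^{-\alpha}$. Then $\mathbb P(\tau^{\nu,N}<\tau_*)\le C(\delta\|u_0\|_{X^0}/\kappa)^p$, and*
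$$\mathbb E\Big(\kappa\int_0^{\tau_*\wedge\tau^{\nu,N}}\|u^{\nu,N}-u^{0,\infty}\|_q^{2p}\,dt\Big)^{1/2}\le C\delta^p\|u_0\|_{X^0}^p .$$

In particular, the Euler solution is the limit of smooth solutions of Stratonovich equations with smooth noise.

**Theorem 4 (anomalous dissipation).** *In the same setting let $a=0$, $N=\infty$, $u_0\in L^p$ and $\nu\in(0,\kappa]$. Then $u=u^{\nu,\infty}$ satisfies*
$$\|u(t)\|_2^2+2\nu\int_0^t\|\nabla u\|_2^2=\|u_0\|_2^2\qquad(t\le\tau^{\nu,\infty}).$$
*For every $T>0$,*
$$\mathbb E\Big[\mathbf 1_{\{\tau_*=\infty\}}\,2\nu\int_0^T\|\nabla u\|_2^2\,dt\Big]\ge\mathbb P(\tau_*=\infty)\,\|u_0\|_2^2-Ce^{-c\kappa T}\|u_0\|_p^2 .$$

The right side is independent of $\nu$, and it is positive for $u_0\neq0$ and large $\kappa$. The dissipation comes from the cascade driven by the noise. Earlier results of this kind concern weak solutions with a time-dependent noise [HPZZ], or use a viscosity-dependent noise [A3].

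**Scope.** The exponent $\alpha_0$ is small, and I do not compute it. The global statements need $\kappa$ large compared with the datum. Domains with boundary are not treated.

### 1.4 Method

Consider the solution at frequency $\lambda$. The noise modes above $\lambda$ produce an eddy viscosity of order $\kappa\lambda^{-2\alpha}$. The modes below $\lambda$ mainly sweep the solution along a volume-preserving flow, and this does not change its $L^p$ norm.

The remaining effects are stretching, pressure, transfer from other frequencies and martingale fluctuations. Each is controlled by the variance of a single dyadic shell of the noise, which is of order $\alpha\kappa\lambda^{-2\alpha}$. For small $\alpha$ the eddy viscosity therefore dominates at every scale, however large $\kappa/\nu$ is. We obtain a maximal $L^p$-regularity estimate of order $\gamma=2-2\alpha$ that needs no viscosity (Theorem 9). The nonlinearity is then handled by a contraction argument.

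Eddy viscosity from high-mode noise goes back to [Ga, FL]. The use of the Kraichnan exponent as a small parameter is due to Gawędzki and Kupiainen [GK]. Scale-by-scale enhancement of diffusivity is central to [AV, ABK]. The truncation in Section 5 follows de Bouard and Debussche [BD].

## 2. Preliminaries

The substitution $u(t)=\kappa\tilde u(\kappa t)$ turns $(\kappa,\nu,u_0)$ into $(1,\nu/\kappa,u_0/\kappa)$. **From now on $\kappa=1$.** In Sections 2–4, $p\in[2,\infty)$ is arbitrary. Unless stated otherwise, constants do not depend on $\alpha$, $\nu$, $N$ or the frequency.

### Littlewood–Paley theory

Fix a smooth radial $\varphi\ge0$, supported in $\frac12\le|\xi|\le2$, with $\sum_{j\in\mathbb Z}\varphi(2^{-j}\xi)=1$ for $\xi\ne0$. Put $\lambda_j=2^j$ and $\Delta_j=\varphi(D/\lambda_j)$, where $D=-i\nabla$. For mean-zero $u$ we have $u=\sum_{j\ge0}\Delta_ju$. Define
$$\|u\|_{X^r}^p=\sum_{j\ge0}\lambda_j^{rp}\|\Delta_ju\|_p^p,\qquad R_j(u)=\sum_{i\ge0}\min\{2^{i-j},2^{-(i-j)/2}\}\,\|\Delta_iu\|_p .$$
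Clearly $\|\Delta_ju\|_p\le R_j(u)$. Young's inequality for sequences gives
$$\sum_j\lambda_j^{rp}R_j(u)^p\le C(p,r_1)\,\|u\|_{X^r}^p\qquad(0\le r\le r_1<1).\tag{2.1}$$

We use Bernstein's inequalities and the boundedness of $\Pi$ on $L^p$. We also use the following consequence of Poisson summation: if $m$ is supported in $|\xi|\le4$, then
$$\|m(D/\lambda)\|_{L^p\to L^p}\lesssim\|m\|_{C^4}.\tag{2.2}$$

### Lattice sums

Summing over dyadic shells gives, for $L\ge\frac18$,
$$\sum_{|l|>L}\theta_l^2\asymp L^{-2\alpha},\qquad \sum_{|l|\le L}\theta_l^2|l|^2\lesssim\alpha L^{\gamma},\qquad \sum_{|l|>L}\frac{\theta_l^2}{|l|}\lesssim\alpha L^{-1-2\alpha}.\tag{2.3}$$
The first sum carries no factor $\alpha$, because $\alpha/(1-2^{-2\alpha})\asymp1$.

If $H$ is smooth on the unit sphere and has mean zero, then
$$\Big|\sum_{L<|l|\le N}\theta_l^2H(l/|l|)\Big|\lesssim_H\alpha L^{-2\alpha}.\tag{2.4}$$
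To see this, consider a shell $\varrho<|l|\le\varrho'$ with $\varrho'\le2\varrho$. The integral of $|l|^{-3-2\alpha}H(l/|l|)$ over the shell vanishes. The lattice sum differs from it by $O(\varrho^{-1-2\alpha})$, since the gradient is $O(\varrho^{-4-2\alpha})$ and $O(\varrho^2)$ unit cubes meet the boundary. (For $\varrho\le4$ this bound is trivial.) Summing over dyadic shells gives (2.4).

### The corrector

Write $\sigma_n=\sum_{h=\pm l_n}w_h\,z\,e_h$, where $|w_h|=\theta_n/\sqrt2$ and $z\perp l_n$. With the convention $(h\otimes z)v=(z\cdot v)h$,
$$B_nu=\sum_{h=\pm l_n}w_h\,e_h\,b_h(D)u,\qquad b_h(k)=i\,\Pi_{k+h}\big[(z\cdot k)I+a\,h\otimes z\big]\Pi_k .\tag{2.5}$$
When the squares of the cosine and sine operators are added, the terms that shift frequencies by $\pm2l$ cancel. What remains is the multiplier $\theta_l^2\sum_{h=\pm l}b_{-h}(k+h)b_h(k)$. We claim that
$$b_{-l}(k+l)\,b_l(k)=-(z\cdot k)^2M_l(k),\qquad M_l(k)=\begin{cases}\Pi_k\Pi_{k+l}\Pi_k,&a=0,\\ \Pi_k,&a=1.\end{cases}$$
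For $a=0$ this is immediate, and for $k+l=0$ both sides vanish. Let $a=1$ and $k+l\neq0$. The matrix $(z\cdot k)I-l\otimes z$ maps $k+l$ to $(z\cdot k)k$, which $\Pi_k$ annihilates. The middle projection can therefore be dropped, and the claim follows from $(l\otimes z)^2=0$.

Summing over $z$ shows that $S_N$ is the Fourier multiplier
$$S_N(k)=-\frac12\sum_{0<|l|\le N}\theta_l^2\,|\Pi_lk|^2M_l(k).\tag{2.6}$$
The operator with symbol $\Pi_{k+l}$ is $e_{-l}\Pi e_l$, which is bounded on $L^p$ uniformly in $l$. Hence (2.3) gives
$$\|\Delta_j(S_\infty-S_N)u\|_p\lesssim N^{-2\alpha}\lambda_j^2\|\Delta_ju\|_p .\tag{2.7}$$

## 3. The estimate for one dyadic block

Fix $j\ge0$ and write $\lambda=\lambda_j$, $v=\Delta_ju$ and $R=R_j(u)$. Call the mode $n$ **low** if $|l_n|\le\lambda/8$, and **high** otherwise. Set
$$A_n=\sigma_n\cdot\nabla,\qquad K_n=\Delta_jB_n-A_n\Delta_j,\qquad J_n=K_nB_n-A_nK_n .$$

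**Lemma 5 (commutators).** *For low $n$,*
$$\|K_nu\|_p\lesssim\theta_n|l_n|R,\qquad \|J_nu\|_p\lesssim\theta_n^2|l_n|^2R .$$

*Proof.* Let $h,h'$ range over $\pm l_n$. By (2.5) and $z\perp l_n$,
$$K_nu=\sum_hw_he_h\,c_h(D)u,\qquad J_nu=\sum_{h,h'}w_hw_{h'}e_{h+h'}\,d_{h,h'}(D)u,$$
where
$$c_h(k)=\varphi\Big(\frac{k+h}\lambda\Big)b_h(k)-i(z\cdot k)\,\varphi\Big(\frac k\lambda\Big)\Pi_k,$$
$$d_{h,h'}(k)=c_{h'}(k+h)\,b_h(k)-i(z\cdot k)\,c_{h'}(k).$$

Now keep $z$ fixed and let $h,h'$ vary in the ball of radius $\lambda/8$. By homogeneity,
$$c_{\lambda\eta}(\lambda\xi)=\lambda\,\tilde c(\xi,\eta),\qquad d_{\lambda\eta,\lambda\eta'}(\lambda\xi)=\lambda^2\,\tilde d(\xi,\eta,\eta'),$$
where $\tilde c$ and $\tilde d$ do not depend on $\lambda$. They vanish unless $\frac14\le|\xi|\le\frac94$. They are smooth in all variables, including $z$, because on the support of each term every projection is evaluated away from the origin.

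We have $b_0(k)=i(z\cdot k)\Pi_k$ and $c_{h'}(k)\Pi_k=c_{h'}(k)$. Hence $\tilde c$ vanishes for $\eta=0$, and $\tilde d$ vanishes both for $\eta=0$ and for $\eta'=0$. Their $C^4$ norms in $\xi$ are therefore $O(|\eta|)$ and $O(|\eta||\eta'|)$.

By (2.2), $c_h(D)$ and $d_{h,h'}(D)$ have norms $O(|h|)$ and $O(|h||h'|)$ on $L^p$. In both, $u$ may be replaced by $\sum_{|i-j|\le2}\Delta_iu$, whose $L^p$ norm is $O(R)$. ∎

**Lemma 6 (square functions).** *We have*
$$\Big\|\Big(\sum_{n\ \mathrm{high}}|\Delta_jB_nu|^2\Big)^{1/2}\Big\|_p\lesssim\sqrt\alpha\,\lambda^{\gamma/2}R,\tag{3.1}$$
$$\Big\|\Big(\sum_{|l_n|>L}|\Delta_jB_nu|^2\Big)^{1/2}\Big\|_p\lesssim L^{-\alpha}\lambda R\qquad(L\ge\tfrac12).\tag{3.2}$$

*Proof.* Since $\Pi\nabla(w\cdot\sigma_n)=0$, we can write $B_nw=\Pi(G(w)\sigma_n)$, where $G(w)_{ik}=\partial_kw^i-a\,\partial_iw^k$. No derivative now falls on $\sigma_n$.

Let $\Gamma$ be the matrix kernel of $\Delta_j\Pi$. By Plancherel, $\|\Gamma\|_2^2\lesssim\lambda^3$. We have
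$$\Delta_jB_nw(x)=\int\Gamma(x-y)\,G(w)(y)\,\sigma_n(y)\,dy .$$
For any set $\mathcal I$ of modes, Bessel's inequality for the system $\sigma_n/\theta_n$ gives the pointwise bound
$$\sum_{n\in\mathcal I}|\Delta_jB_nw|^2\lesssim\Big(\sup_{n\in\mathcal I}\theta_n^2\Big)\ |\Gamma|^2*|\nabla w|^2 .$$
Young's inequality in $L^{p/2}$ then yields
$$\Big\|\Big(\sum_{n\in\mathcal I}|\Delta_jB_nw|^2\Big)^{1/2}\Big\|_p\lesssim\Big(\sup_{n\in\mathcal I}\theta_n\Big)\lambda^{3/2}\|\nabla w\|_p .$$

Take $w=\Delta_iu$ and put $\Lambda=\max(\lambda_i,\lambda)$. A high mode contributes only if $|l_n|\ge\Lambda/32$. This is clear for $i\le j+2$. For $i\ge j+3$, the Fourier supports force $|l_n|\ge\lambda_i/2-2\lambda\ge\lambda_i/4$.

For any $L>0$, the high modes with $|l_n|>L$ therefore contribute at most a constant times
$$\sqrt\alpha\,L^{-\alpha}\Lambda^{-3/2}\lambda^{3/2}\lambda_i\|\Delta_iu\|_p=\sqrt\alpha\,L^{-\alpha}\lambda\min\{2^{i-j},2^{-(i-j)/2}\}\|\Delta_iu\|_p .$$
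Summing over $i$ proves the high-mode part of (3.2). With $L=\lambda/8$ it proves (3.1).

For low modes, Lemma 5 and Bernstein's inequality give $\|\Delta_jB_nu\|_p\lesssim\theta_n\lambda R$. The triangle inequality in $L^{p/2}$ and (2.3) complete the proof of (3.2). ∎

Let $\Phi(v)=\|v\|_p^p$. On trigonometric polynomials of bounded degree, $\Phi$ is $C^2$, and
$$\Phi'(v)[h]=p\int|v|^{p-2}v\cdot h,\qquad |\Phi''(v)[h,h']|\le p(p-1)\int|v|^{p-2}|h||h'| .$$

**Lemma 7 (eddy viscosity).** *Let $(\nu,N)$ be admissible, and let $S^{\mathrm{hi}}$ be the part of $S_N$ coming from high modes. There is $c_0=c_0(p)>0$ such that*
$$\Phi'(v)\big[\nu\Delta v+S^{\mathrm{hi}}v\big]\le(-c_0+C\alpha)\,\lambda^\gamma\|v\|_p^p .$$

*Proof.* We make two replacements in (2.6), restricted to $|l|>\lambda/8$.

First, if $a=0$, replace $\Pi_{k+l}$ by $\Pi_l$. On functions with spectrum in $\lambda/2\le|k|\le2\lambda$, the multiplier $\Pi_{k+l}-\Pi_l$ has $L^p$ operator norm $O(\lambda/|l|)$. For $|l|\ge8\lambda$ this follows from (2.2), and for $|l|<8\lambda$ from the boundedness of $\Pi$. By the third bound in (2.3), the replacement changes $S^{\mathrm{hi}}v$ by $O(\alpha\lambda^\gamma\|v\|_p)$ in $L^p$.

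The summand is now $\theta_l^2$ times $|\Pi_lk|^2\Pi_k\Pi_l\Pi_k$ if $a=0$, and $\theta_l^2$ times $|\Pi_lk|^2\Pi_k$ if $a=1$. These matrices are polynomials in $l/|l|$, with coefficients that are smooth and homogeneous of degree two in $k\ne0$. Their spherical means are $\frac25|k|^2\Pi_k$ and $\frac23|k|^2\Pi_k$. Replace them by these means. By (2.4) and (2.2), the error is again $O(\alpha\lambda^\gamma\|v\|_p)$.

We have shown that
$$\|\nu\Delta v+S^{\mathrm{hi}}v-\mu\Delta v\|_p\lesssim\alpha\lambda^\gamma\|v\|_p\quad\text{for a number}\quad \mu\ge\nu+\frac15\sum_{\lambda/8<|l|\le N}\theta_l^2 .$$
Admissibility and (2.3) give $\sum_{|l|>N}\theta_l^2\lesssim\nu$. Therefore $\mu\gtrsim\sum_{|l|>\lambda/8}\theta_l^2\gtrsim\lambda^{-2\alpha}$.

It remains to use the standard inequality $-\Phi'(v)[\Delta v]\gtrsim\lambda^2\|v\|_p^p$ (cf. [BCD, Chapter 2]). We recall its proof. Put $Q=\int|v|^{p-2}|\nabla v|^2$, so that $-\Phi'(v)[\Delta v]\ge pQ$. Write $v=\operatorname{div}w$ with $w=\nabla\Delta^{-1}v$, so that $\|w\|_p\lesssim\lambda^{-1}\|v\|_p$. Integration by parts and Hölder's inequality give
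$$\|v\|_p^p\lesssim\int|w||v|^{p-2}|\nabla v|\lesssim\lambda^{-1}\|v\|_p^{p/2}Q^{1/2}.$$
Thus $Q\gtrsim\lambda^2\|v\|_p^p$. ∎

Now consider the linear equation
$$du=\big[(\nu\Delta+S_N)u+f\big]dt+\sum_n\big[-\mathbf 1_{|l_n|\le N}B_nu+g_n\big]dW^n,\qquad u(0)=u_0,\tag{L}$$
with progressively measurable $f$ and $g$. Solutions up to a stopping time are defined coefficient by coefficient as before, but their paths need only be locally in $L^2_tL^2_x$. We measure the sources by
$$F_j=\lambda_j^{-\gamma}\|\Delta_jf\|_p+\lambda_j^{1-\gamma}\Big\|\Big(\sum_n|\Delta_jg_n|^2\Big)^{1/2}\Big\|_p .$$

**Proposition 8.** *Let $(\nu,N)$ be admissible and let $u$ solve (L). Then $d\|v\|_p^p=I_j\,dt+d\mathcal M_j$, where $\mathcal M_j$ is a continuous local martingale and*
$$I_j\le\lambda^\gamma\Big[-c_0\|v\|_p^p+C\big(\alpha R^p+R^{p-1}F_j+R^{p-2}F_j^2\big)\Big],\tag{3.3}$$
$$\frac{d\langle\mathcal M_j\rangle}{dt}\le C\lambda^\gamma\|v\|_p^p\,(R+F_j)^p .\tag{3.4}$$

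*Proof.* The process $v$ is a finite-dimensional Itô process, so Itô's formula applies to $\Phi(v)$ however rough $u$ is. We write $\Phi'$ and $\Phi''$ for the derivatives at $v$. Below, sums involving $B_n$ are restricted to $|l_n|\le N$.

*Low modes.* A low mode contributes to the drift the term
$$\tfrac12\Phi'[\Delta_jB_n^2u]+\tfrac12\Phi''[\Delta_jB_nu,\Delta_jB_nu].\tag{3.5}$$
By the definitions of $K_n$ and $J_n$,
$$\Delta_jB_nu=A_nv+K_nu,\qquad \Delta_jB_n^2u=A_n(A_nv+2K_nu)+J_nu .$$
Since $\operatorname{div}\sigma_n=0$, the integrals of $A_n|v|^p$ and of $A_n(|v|^{p-2}v\cdot h)$ vanish for every smooth $h$. That is,
$$\Phi'[A_nv]=0,\qquad \Phi'[A_nh]+\Phi''[A_nv,h]=0 .$$
Taking $h=A_nv+2K_nu$, we find that (3.5) equals
$$\tfrac12\Phi'[J_nu]+\tfrac12\Phi''[K_nu,K_nu].$$
By Lemma 5 and (2.3), the sum over low modes is $O(\alpha\lambda^\gamma R^p)$.

The martingale coefficient of a low mode is $-\Phi'[K_nu]$. The sum of the squares of these coefficients is $O(\alpha\lambda^\gamma\|v\|_p^{2p-2}R^2)$.

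*High modes.* Lemma 7 bounds the contribution of $\nu\Delta+S^{\mathrm{hi}}$. For a sequence $h=(h_n)$ write $[h]=\|(\sum_n|h_n|^2)^{1/2}\|_p$. The inequalities of Hölder and Minkowski give
$$\sum_n|\Phi''[h_n,h'_n]|\lesssim\|v\|_p^{p-2}[h][h'],\qquad \sum_n|\Phi'[h_n]|^2\lesssim\|v\|_p^{2p-2}[h]^2 .\tag{3.6}$$
By (3.1), the high modes add $O(\alpha\lambda^\gamma R^p)$ to the drift and $O(\alpha\lambda^\gamma\|v\|_p^{2p-2}R^2)$ to the quadratic variation.

*Sources.* The force $f$ adds $O(\lambda^\gamma R^{p-1}F_j)$ to the drift. By definition, $[\Delta_jg]\le\lambda^{\gamma-1}F_j$. By (3.2) with $L=\frac12$, we have $[(\Delta_jB_nu)_n]\lesssim\lambda R$. Since $2\gamma-2\le\gamma$, (3.6) shows that $g$ adds at most $C\lambda^\gamma(R^{p-1}F_j+R^{p-2}F_j^2)$ to the drift. It also gives $\sum_n|\Phi'[\Delta_jg_n]|^2\lesssim\lambda^\gamma\|v\|_p^{2p-2}F_j^2$.

Adding these bounds and using $\|v\|_p\le R$ gives (3.3) and (3.4). ∎

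## 4. Maximal regularity without viscosity

**Theorem 9.** *Let $p\ge2$ and $0<r_1<1$. There are $\alpha_1,\omega_0,C>0$, depending only on $(p,r_1)$, with the following property. Let $\alpha\le\alpha_1$, let $(\nu,N)$ be admissible, and let $r\in[0,r_1]$ and $\omega\in[0,\omega_0]$. If $u$ solves (L) up to a stopping time $\tau$ and has paths locally in $L^p_tX^r$, then*
$$\begin{aligned}&\sum_j\lambda_j^{rp-\gamma}\,\mathbb E\sup_{t\le\tau}e^{\omega t}\|\Delta_ju\|_p^p+\mathbb E\int_0^\tau e^{\omega t}\|u\|_{X^r}^p\,dt\\&\qquad\le C\|u_0\|_{X^{r-\gamma/p}}^p+C\,\mathbb E\int_0^\tau e^{\omega t}\sum_j\lambda_j^{rp}F_j^p\,dt .\end{aligned}\tag{4.1}$$
*If the right side is finite, then $u$ has continuous paths in $X^{r-\gamma/p}$.*

*Proof.* Assume the right side is finite. By stopping and monotone convergence, we may assume that $\tau$ and $\int_0^\tau\|u\|_{X^r}^p\,dt$ are bounded.

Take $\omega_0=c_0/2$ and let $\eta>0$. Apply (3.3) and Young's inequality to $e^{\omega t}\|\Delta_ju\|_p^p$. After localizing the martingale, we obtain
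$$\frac{c_0}2\lambda_j^\gamma\,\mathbb E\int_0^\tau e^{\omega t}\|\Delta_ju\|_p^p\,dt\le\|\Delta_ju_0\|_p^p+\lambda_j^\gamma\,\mathbb E\int_0^\tau e^{\omega t}\big[C(\alpha+\eta)R_j^p+C_\eta F_j^p\big]dt .$$
Multiply by $\lambda_j^{rp-\gamma}$ and sum over $j$. By (2.1), the terms containing $R_j$ can be absorbed on the left once $\alpha$ and $\eta$ are small in terms of $(p,r_1)$. This bounds the second term in (4.1).

Next put $y_j=\sup_{t\le\tau}e^{\omega t}\|\Delta_ju\|_p^p$ and $z_j=\lambda_j^\gamma\int_0^\tau e^{\omega t}(R_j+F_j)^p\,dt$. By (3.3), (3.4) and the Burkholder–Davis–Gundy inequality,
$$\mathbb Ey_j\le\|\Delta_ju_0\|_p^p+C\,\mathbb Ez_j+C\,\mathbb E(y_jz_j)^{1/2}.$$
Stop so that $y_j$ is bounded, absorb, and remove the stopping. This gives $\mathbb Ey_j\lesssim\|\Delta_ju_0\|_p^p+\mathbb Ez_j$. Summing with weights $\lambda_j^{rp-\gamma}$ and using (2.1) and the first step proves (4.1).

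Finally, (4.1) shows that the series of continuous processes $\sum_j\Delta_ju$ converges in $X^{r-\gamma/p}$ uniformly in time, almost surely. ∎

From now on $\alpha$ is small enough that Theorem 9 also holds with $p=2$ and $r=0$. For $p=2$ the $X^0$ norm is equivalent to the $L^2$ norm. Hence **solutions of (L) are unique**, up to any stopping time.

For existence we start from the variational theorem [LR, Theorems 4.2.4 and 4.2.5]. Let $V\subset H\subset V^*$ be a Gelfand triple of Hilbert spaces. Let $\mathcal A:V\to V^*$ and $(\mathcal B_n):V\to\ell^2(H)$ be bounded and linear, with
$$2\langle\mathcal Au,u\rangle+\sum_n\|\mathcal B_nu\|_H^2\le-c\|u\|_V^2+C\|u\|_H^2 .$$
Let $u_0\in H$, and let $f\in L^2(\Omega\times(0,T);V^*)$ be progressive. Then $du=(\mathcal Au+f)dt+\sum_n\mathcal B_nu\,dW^n$ has a unique solution with paths in $C([0,T];H)\cap L^2(0,T;V)$, and Itô's formula holds for $\|u\|_H^2$. By stopping, it is enough that $f$ has paths in $L^2(0,T;V^*)$.

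Write $\mathcal E^m=C_tH^m\cap L^2_{t,\mathrm{loc}}H^{m+1}$.

**Lemma 10.** *Let $\nu>0$ and $g=0$. Suppose either that $N<\infty$ and $m\ge0$, or that $a=0$ and $m=0$. If $u_0\in H^m$ and $f$ has paths in $L^2_{\mathrm{loc}}([0,\infty);H^{m-1})$, then (L) has a global solution with paths in $\mathcal E^m$.*

*Proof.* We check coercivity for $V=H^{m+1}$ and $H=H^m$. Here constants may depend on all parameters.

If $a=0$ and $m=0$, each $B_n$ is skew-symmetric, so $2\langle S_Nu,u\rangle+\sum\|B_nu\|_2^2=0$. Boundedness follows from $\sum_n\theta_n^2<\infty$.

If $N<\infty$, pairing sines with cosines shows that $2\langle S_Nu,u\rangle_{H^m}+\sum\|B_nu\|_{H^m}^2$ equals
$$\sum_k\sum_{|l|\le N}\theta_l^2\sum_z\Big[|k+l|^{2m}|b_l(k)\hat u_k|^2-|k|^{2m}(z\cdot k)^2\langle M_l(k)\hat u_k,\hat u_k\rangle\Big].$$
For fixed $l$ we have $b_l(k)=i(z\cdot k)\Pi_k+O(1)$ and $M_l(k)=\Pi_k+O(|k|^{-1})$. The bracket is therefore $O(|k|^{2m+1}|\hat u_k|^2)$. The whole sum is at most $\nu\|u\|_{H^{m+1}}^2+C\|u\|_{H^m}^2$, and the viscous term gives coercivity. ∎

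For continuous adapted processes define
$$\|u\|_{\mathcal Y^\beta}^p=\mathbb E\sup_{t\ge0}\|u(t)\|_{X^\beta}^p+\mathbb E\int_0^\infty\|u\|_{X^{\beta+\gamma/p}}^p\,dt .$$

**Proposition 11.** *In the setting of Theorem 9 let $r>0$ and $g=0$. For $u_0\in X^{r-\gamma/p}$ and progressive $f\in L^p(\Omega\times\mathbb R_+;X^{r-\gamma})$, equation (L) has a global solution, and*
$$\|u\|_{\mathcal Y^{r-\gamma/p}}\lesssim\|u_0\|_{X^{r-\gamma/p}}+\|f\|_{L^p(\Omega\times\mathbb R_+;X^{r-\gamma})}.\tag{4.2}$$

*Proof.* By (4.1), linearity and density, it suffices to construct a solution with paths locally in $L^p_tX^r$ when $u_0$ and $f$ have finitely many Fourier modes. For $N<\infty$ this is Lemma 10 with $m$ large.

Let $N=\infty$. For $L\in\mathbb N$ let $u^L$ be the solution for the admissible pair $(\nu+L^{-2\alpha},L)$. By (4.1), a subsequence converges weakly to some $u$ in the reflexive space of progressive elements of $L^p(\Omega\times\mathbb R_+;X^r)$. Note that $X^r\subset L^2$.

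Fix $k$ and $T$. By (3.2) with exponent $2$, the map
$$w\mapsto\sum_n\int_0^\cdot\widehat{B_nw}(k)\,dW^n$$
is bounded from progressive $L^2(\Omega\times(0,T);L^2)$ to $L^2(\Omega\times(0,T))$. It is therefore weakly continuous. Its part with $|l_n|>L$ has norm $O(L^{-\alpha})$. Also $S_L(k)\to S_\infty(k)$.

We may thus pass to the weak limit in the equation for the $k$-th Fourier coefficient. The limit identity holds almost everywhere on $\Omega\times(0,T)$, and its right side provides a continuous version of $\hat u_k$. ∎

## 5. Proof of Theorem 1 and Corollary 2

Fix $(p,q,s)$ as in (1.3). Then $q>4$ and $r_1:=s+2/p<1$. Choose $\alpha_0$ so small that Section 4 applies with this $r_1$, and that for $0\le\alpha\le\alpha_0$
$$s+\frac\gamma p-\gamma+1+\frac6q-\frac3p<0,\qquad \frac\gamma{2p}-2\alpha>\frac3p-\frac3q .\tag{5.1}$$
This is possible because, by (1.3), both inequalities hold at $\alpha=0$.

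Put $Z_t=L^{2p}(0,t;L^q)$ and $Z=Z_\infty$. Let $\mathcal Z$ be the space of progressive elements of $L^p(\Omega;Z)$.

### Two deterministic estimates

Since $q/2\le p$, Bernstein's inequality gives
$$\|\Delta_j\Pi\operatorname{div}(u\otimes u')\|_p\lesssim\lambda_j^{1+6/q-3/p}\|u\|_q\|u'\|_q .$$
By the first inequality in (5.1),
$$\|\Pi\operatorname{div}(u\otimes u')\|_{X^{s+\gamma/p-\gamma}}\lesssim\|u\|_q\|u'\|_q .\tag{5.2}$$

The second inequality in (5.1) gives $X^{\gamma/(2p)-2\alpha}\subset L^q$. By Cauchy–Schwarz in $j$, it follows that $\|u\|_q^{2p}\lesssim\|u\|_{X^{-2\alpha}}^p\|u\|_{X^{\gamma/p-2\alpha}}^p$. Hence, uniformly in $T\le\infty$,
$$\|u\|_{Z_T}^p\lesssim\sup_{t\le T}\|u\|_{X^{-2\alpha}}^p+\int_0^T\|u\|_{X^{\gamma/p-2\alpha}}^p\,dt .\tag{5.3}$$
In particular, $\|u\|_{\mathcal Z}\lesssim\|u\|_{\mathcal Y^\beta}$ for every $\beta\ge-2\alpha$.

### The truncated equation

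Let $\rho>0$. It will be chosen, depending only on $(p,q,s)$, small enough for the finitely many absorptions below. Let $\chi$ equal $1$ on $[0,\rho]$, vanish on $[2\rho,\infty)$, and be affine in between. Define
$$(\mathcal Tu)(t)=\chi(\|u\|_{Z_t})\,u(t),\qquad \mathcal N(u)=\Pi\operatorname{div}(\mathcal Tu\otimes\mathcal Tu).$$
Both maps preserve progressive measurability. Moreover,
$$\|\mathcal Tu\|_Z\le2\rho,\qquad \|\mathcal Tu-\mathcal Tu'\|_Z\le3\|u-u'\|_Z .$$
The first bound is clear. For the second, let $t_u=\sup\{t:\|u\|_{Z_t}\le2\rho\}$, and assume without loss of generality that $t_{u'}\le t_u$. The difference vanishes after $t_u$. Before $t_u$, its $L^q$ norm is at most $\rho^{-1}\|u-u'\|_Z\|u(t)\|_q+\|u(t)-u'(t)\|_q$. Integrating in time gives the bound.

By (5.2) and Hölder's inequality in time,
$$\|\mathcal N(u)-\mathcal N(u')\|_{L^p(\mathbb R_+;X^{s+\gamma/p-\gamma})}\lesssim\rho\,\|u-u'\|_Z .\tag{5.4}$$

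Map $u\in\mathcal Z$ to the solution of (L) with datum $u_0$, $f=-\mathcal N(u)$ and $g=0$. By (4.2), (5.3) and (5.4), this is a contraction of $\mathcal Z$ for small $\rho$, whatever the size of $u_0$. Let $U=U^{\nu,N}$ be its fixed point.

For $\beta\in\{0,s\}$, (4.2) and (5.4) give $\|U\|_{\mathcal Y^\beta}\lesssim\|u_0\|_{X^\beta}+\rho\|U\|_{\mathcal Z}$, and likewise for differences. After absorption,
$$\|U\|_{\mathcal Z}\lesssim\|U\|_{\mathcal Y^\beta}\lesssim\|u_0\|_{X^\beta},\qquad \|U-U'\|_{\mathcal Y^\beta}\lesssim\|u_0-u_0'\|_{X^\beta},\tag{5.5}$$
where $U'$ is the fixed point for the datum $u_0'$.

To obtain decay, note that (5.2) and Cauchy–Schwarz give
$$\int_0^Te^{\omega_0t}\|\mathcal N(U)\|_{X^{s+\gamma/p-\gamma}}^p\,dt\lesssim\rho^p\,\|e^{\omega_0t/p}U\|_{Z_T}^p .$$
For $T<\infty$ the right side has finite expectation. Apply (4.1) on $[0,T]$, absorb this term using (5.3), and let $T\to\infty$. For $\beta\in\{0,s\}$ we obtain
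$$\|e^{\omega_0t/p}U\|_{\mathcal Y^\beta}\lesssim\|u_0\|_{X^\beta}.\tag{5.6}$$

### Existence and global existence

Set $\tau^{\nu,N}=\inf\{t:\|U\|_{Z_t}\ge\rho\}$. The process $\|U\|_{Z_t}$ is continuous and starts at zero, so $\tau^{\nu,N}>0$. Up to this time $\mathcal TU=U$, so $u^{\nu,N}:=U$ is a local solution.

Part 2 now follows from (5.5) and (5.6). Part 3 follows from Markov's inequality:
$$\mathbb P(\tau^{\nu,N}<\infty)\le\rho^{-p}\|U\|_{\mathcal Z}^p\le C\|u_0\|_{X^0}^p .$$

### Uniqueness

Let $(u,\tau)$ and $(u',\tau')$ be local solutions with the same datum, and let $w=u-u'$. Fix $T<\infty$ and put $\bar\tau=\tau\wedge\tau'\wedge T$. For integers $k\ge0$ define
$$\tau_k=\bar\tau\wedge\inf\Big\{t:\int_0^{t\wedge\bar\tau}\big(\|u\|_q^{2p}+\|u'\|_q^{2p}\big)\ge k\rho^{2p}\Big\}.$$
Then $\tau_0=0$, and almost surely $\tau_k=\bar\tau$ for large $k$.

Suppose $w=0$ up to $\tau_k$. Then $w$ solves (L) up to $\tau_{k+1}$, with zero datum, $g=0$ and
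$$f=-\mathbf 1_{(\tau_k,\tau_{k+1}]}\,\Pi\operatorname{div}(w\otimes u+u'\otimes w).$$
We have $\|w\|_{Z_{\tau_{k+1}}}\le2\rho$. By (5.2), $\|f\|_{L^p(\mathbb R_+;X^{\gamma/p-\gamma})}\lesssim\rho\|w\|_{Z_{\tau_{k+1}}}$.

By uniqueness for (L), $w$ agrees up to $\tau_{k+1}$ with the solution given by Proposition 11. Hence (4.2) and (5.3) yield
$$\mathbb E\|w\|_{Z_{\tau_{k+1}}}^p\le C\rho^p\,\mathbb E\|w\|_{Z_{\tau_{k+1}}}^p<\infty .$$
For small $\rho$ this forces $w=0$ up to $\tau_{k+1}$. Induction on $k$ proves part 1.

### Smoothness

Let $N<\infty$, so that $\nu>0$, and let $u_0\in L^2$. Since $q\ge4$ and $2p\ge4$, the force $\mathcal N(U)$ has paths in $L^2_{\mathrm{loc}}H^{-1}$. By Lemma 10 and uniqueness for (L), $U$ has paths in $\mathcal E^0$.

Put $\epsilon=1-1/p-3/q$. By (1.3), $0<\epsilon<1$. Suppose $U\in\mathcal E^m$ on $[t_0,\infty)$ for some $m\ge0$. Interpolation gives $U\in L^{2p/(p-1)}_{\mathrm{loc}}H^{m+1-1/p}$ there. Bony's decomposition and Bernstein's inequality give the standard product estimate [BCD, Chapter 2]
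$$\|U\otimes U\|_{H^{m+\epsilon}}\lesssim\|U\|_q\|U\|_{H^{m+\epsilon+3/q}}=\|U\|_q\|U\|_{H^{m+1-1/p}} .$$
Since $\frac1{2p}+\frac{p-1}{2p}=\frac12$, we get $\mathcal N(U)\in L^2_{\mathrm{loc}}H^{m+\epsilon-1}$ on $[t_0,\infty)$.

Let $\zeta(t)$ be smooth and vanish on $[0,t_0]$. Then $\zeta U$ solves (L) with zero datum and force $\zeta'U-\zeta\mathcal N(U)$. By Lemma 10 and uniqueness, $\zeta U\in\mathcal E^{m+\epsilon}$. Iterating, we find $U\in C((0,\infty);H^m)$ for all $m$.

If $u_0\in H^1$, run the same iteration from $t_0=0$ without $\zeta$, with $\min(m+\epsilon,1)$ in place of $m+\epsilon$. This gives $U\in\mathcal E^1$ on $[0,\infty)$ and completes the proof of Theorem 1. ∎

### Proof of Corollary 2

We return to general $\kappa$. Decreasing $p$ if necessary, assume $p\le4$. Take $s=0$ and any $q$ satisfying (1.3); then $q<6$. Fix $\alpha=\alpha_0$. Take $\kappa=C'M\varepsilon^{-1/p}$ with $C'$ large, and then a finite $N\ge1$ with $\kappa N^{-2\alpha}\le\nu$. The first assertion is Theorem 1 with $a=1$.

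Now let $u_0\in H^1$. By [GC, Theorem 2.5], the maximal solution is continuous in $H^1$ on $[0,\Theta)$, and
$$\sup_{t<\Theta}\|u\|_{H^1}^2+\int_0^\Theta\|u\|_{H^2}^2\,dt=\infty\qquad\text{a.s. on }\{\Theta<\infty\}.$$
Since $H^1\subset L^q$, it is a local solution in our sense up to each of its localizing times. By part 1, it agrees with $u^{\nu,N}$ before $\Theta\wedge\tau^{\nu,N}$. By part 4, the displayed quantity is finite on $\{\Theta<\infty,\ \tau^{\nu,N}=\infty\}$. This event is therefore null. ∎

## 6. The inviscid limit

We again take $\kappa=1$.

### Proof of Theorem 3

Let $(\nu,N)$ be admissible and $\nu'\ge0$. Put $U=U^{\nu,N}$ and $U'=U^{\nu',\infty}$. The difference $U-U'$ solves (L) with parameters $(\nu',\infty)$, zero datum, and
$$f=(\nu-\nu')\Delta U+(S_N-S_\infty)U-\mathcal N(U)+\mathcal N(U'),\qquad g_n=\mathbf 1_{|l_n|>N}B_nU .$$
By (2.7) and (3.2),
$$F_j\lesssim\big(|\nu-\nu'|+N^{-\alpha}\big)\lambda_j^{2\alpha}R_j(U)+\lambda_j^{-\gamma}\big\|\Delta_j(\mathcal N(U)-\mathcal N(U'))\big\|_p .$$
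Apply Theorem 9 with $r=\gamma/p-2\alpha$, which is positive by (5.1). Using (2.1) and (5.4), we get
$$\|U-U'\|_{\mathcal Y^{-2\alpha}}\lesssim\big(|\nu-\nu'|+N^{-\alpha}\big)\|U\|_{\mathcal Y^0}+\rho\|U-U'\|_{\mathcal Z}.$$
By (5.3), absorption and (5.5),
$$\|U^{\nu,N}-U^{\nu',\infty}\|_{\mathcal Z}\lesssim\big(|\nu-\nu'|+N^{-\alpha}\big)\|u_0\|_{X^0}.\tag{6.1}$$

Write $U^\nu=U^{\nu,\infty}$ and define
$$Y(t)=\|U^0\|_{Z_t}+\sum_{m\ge0}\ \max_{0\le i<2^m}\big\|U^{(i+1)2^{-m}}-U^{i2^{-m}}\big\|_{Z_t}.$$
By (6.1), the $m$-th term at $t=\infty$ has $L^p(\Omega)$ norm $O(2^{m/p-m}\|u_0\|_{X^0})$. The series therefore converges uniformly in $t$, almost surely. Thus $Y$ is continuous and adapted, $Y(0)=0$, and $\mathbb E\,Y(\infty)^p\lesssim\|u_0\|_{X^0}^p$.

For dyadic $\nu\in[0,1]$, the binary expansion of $\nu$ shows that $\|U^\nu\|_{Z_t}\le Y(t)$ for all $t$. By (6.1), the same holds almost surely for each $\nu\in[0,1]$.

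Set $\tau_*=\inf\{t:Y(t)\ge\rho/2\}$. Then $0<\tau_*\le\tau^{\nu,\infty}$ almost surely for each $\nu\in[0,1]$. Markov's inequality gives $\mathbb P(\tau_*<\infty)\lesssim\|u_0\|_{X^0}^p$.

On the event $\{\tau^{\nu,N}<\tau_*\}$ we have $\|U^{\nu,N}-U^0\|_Z\ge\rho/2$. The two remaining assertions therefore follow from (6.1) with $\nu'=0$. ∎

### Proof of Theorem 4

Let $U=U^{\nu,\infty}$. As before, $\mathcal N(U)$ has paths in $L^2_{\mathrm{loc}}H^{-1}$. By Lemma 10 and uniqueness for (L), $U$ is the variational solution in $\mathcal E^0$.

Apply Itô's formula to $\|U\|_2^2$. All noise terms cancel, because the $B_n$ are skew-symmetric. Also $\langle\mathcal N(U),U\rangle=0$ whenever $U\in H^1$. This gives the energy equality for $U$ at all times.

In particular $\|U(t)\|_2$ is nonincreasing. For $T\ge1$, the embedding $X^{\gamma/p}\subset L^2$ and (5.6) give
$$e^{\omega_0(T-1)}\,\mathbb E\|U(T)\|_2^p\le\mathbb E\int_{T-1}^Te^{\omega_0t}\|U\|_2^p\,dt\lesssim\|u_0\|_p^p .$$
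For $T\le1$ we have $\|U(T)\|_2\le\|u_0\|_p$. Hence $\mathbb E\|U(T)\|_2^2\le Ce^{-cT}\|u_0\|_p^2$ for all $T$, uniformly in $\nu$.

On $\{\tau_*=\infty\}$ we have $U=u^{\nu,\infty}$ for all times. Multiplying the energy equality by the indicator of this event and taking expectations proves the theorem. ∎
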